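\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[thm]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\MM}{\mathbb M}
\newcommand{\sK}{\mathsf K}
\newcommand{\Vr}{\mathcal V_{\rm res}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ze}{{\rm e}}
\newcommand{\zr}{{\rm r}}
\newcommand{\zh}{{\rm h}}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\kb}[2]{\lvert #1\rangle\langle #2\rvert}
\DeclareMathOperator{\im}{Im}
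\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Div}{div}

\title{Efimov resonances at an embedded three-body threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf MSC 2020:} 81U24, 81U10, 35B34, 35P25

\begin{abstract}
We consider three identical bosons in dimension three whose pair Hamiltonian has a zero resonance and at least one negative eigenvalue, so that the break-up threshold is embedded in the continuous spectrum. The pair interaction decays exponentially, but need not be analytic or local. Assuming that zero is not a three-body eigenvalue, we continue the resolvent around the threshold to every sheet of the logarithm and compute its leading term. This term is log-periodic and is governed by a reflection coefficient $\varsigma$. If $\varsigma\neq0$, the poles near the threshold form an asymptotically geometric sequence, as predicted in the physics literature. For an open and dense set of resonant pair potentials we prove that zero is not an eigenvalue and that $0<|\varsigma|<1$. Infinitely many resonances then accumulate at the threshold, while no eigenvalue lies near it.
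\end{abstract}

\section{Introduction}

This paper determines what becomes of the Efimov effect when two of the particles can form a bound state. We study the Hamiltonian
\begin{equation}
H=H_0+W_{12}+W_{23}+W_{31}
\end{equation}
of three identical bosons in $\R^3$, with the center of mass removed. The pair Hamiltonian $h=-\Delta+W$ is assumed to have a zero resonance. If $h\geq0$, then $H$ has infinitely many negative eigenvalues, which is the Efimov effect~\cite{Ef}. We assume instead that $h$ has negative eigenvalues $-k_1^2\leq\dots\leq-k_N^2$. This is the case for the atoms used in experiments such as~\cite{Kr}. The essential spectrum of $H$ is then $[-k_1^2,\infty)$, and a state with energy near zero can decay into a bound pair and a free particle.

We write $z=-\kappa^2$ and $R(\kappa)=(H+\kappa^2)^{-1}$, and let $\kappa$ vary on the Riemann surface $\Lambda$ of the logarithm. The half-plane $\im z>0$ corresponds to $-\frac\pi2<\arg\kappa<0$. Let $s_0\approx1.00624$ be the positive root of
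\begin{equation}\label{s0}
\sqrt3\,s\cosh(\pi s/2)=8\sinh(\pi s/6).
\end{equation}
Suppose that $W$ decays exponentially and that zero is not an eigenvalue of $H$. We show that $R(\kappa)$, acting between exponentially weighted spaces, continues meromorphically to the small $\kappa$ in any sector of $\Lambda$, and that
\begin{equation}\label{intro-exp}
R(\kappa)=F_0+\frac{F_1+\cO(|\kappa|^{1/2})}{\kappa^{2is_0}-\varsigma+\cO(|\kappa|^{1/2})}\quad\text{as $\kappa\to0$}.
\end{equation}
Here $F_1$ has rank one and $\varsigma\in\C$. The number $1-|\varsigma|^2\geq0$ is the flux which a certain zero energy solution sends into the two-cluster channels. If $\varsigma\neq0$, write $\varsigma=e^{-2\eta_*}\kappa_*^{2is_0}$ with $\eta_*\geq0$ and $\kappa_*>0$. The poles near the threshold are then simple, and their energies are
\begin{equation}\label{intro-law}
z_n=-\kappa_*^2\,e^{2i\eta_*/s_0}\,e^{-2\pi n/s_0}\bigl(1+\cO(e^{-\pi n/(2s_0)})\bigr).
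\end{equation}
The precise statements are Theorems~\ref{thm-exp} and~\ref{thm-res}.

There are two degenerate cases, total absorption ($\varsigma=0$) and total reflection ($|\varsigma|=1$). We do not know whether they occur for special pair potentials. Theorem~\ref{thm-gen} shows that both of them, and also a zero eigenvalue, are absent for an open and dense set of resonant pair potentials. The same is true within the class of radial potentials.

Our starting point is the idea of Jensen and Kova\v{r}\'{\i}k~\cite{JKo} to factor a first order or non-local perturbation as $W=w^*Uw$ through an auxiliary space, with $U$ self-adjoint and unitary, and then to study the threshold in that space, as in~\cite{JN}. For three particles the factored equation is an integral equation in the momentum of the third particle. Its kernel is analytic even if $W$ is rough. We deform the contour of integration so that it avoids the poles due to the bound pairs and winds around the origin as often as needed. We then invert the equation by matching a zero energy problem with a zero-range problem. The off-diagonal choice of $U$ in~\cite{JKo} is used again in the proof of genericity, where it makes $w$ an affine function of the potential.

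We now describe the closest earlier work. The Efimov effect was proved by Yafaev~\cite{Ya}, see also~\cite{OS}, and the eigenvalue counting function was determined in~\cite{So,Ta}. The homogeneous kernel of Section~\ref{sec-two} and its oscillating null solutions go back to Danilov~\cite{Da} and to Minlos and Faddeev~\cite{MF}, and the same kernel is central in~\cite{So}. Geometric sequences of eigenvalues were obtained for zero-range models in~\cite{MF,FFT,BFT}. There are extensions to three clusters~\cite{Wa} and to a spectral gap of a lattice model~\cite{La}. In all these papers the threshold is an edge of the essential spectrum.

Efimov resonances were studied in the physics literature in~\cite{Pe,NSE}. The prediction that the bound pairs enter only through one inelasticity parameter $\eta_*$, as in \eqref{intro-law}, is explained by Braaten and Hammer~\cite{BH}. We are not aware of an earlier proof, even of the existence of infinitely many such resonances. The general theory of many-body resonances~\cite{BC,Ge} requires analyticity of the potentials, at least near infinity, and leaves open what happens at a threshold. Resolvent expansions are known for two particles~\cite{JK,JN,JKo} and at two-cluster thresholds~\cite{SW}. Among our tools, rotation of the momentum contour is a classical computational device~\cite{HS}, and the index argument in weighted spaces is modeled on~\cite{LM}. Generic instability of embedded many-body eigenvalues away from thresholds was studied in~\cite{AHS}.

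Section~\ref{sec-setup} contains the assumptions. Section~\ref{sec-two} collects facts on the two-body problem and on the zero-range operator. In Section~\ref{sec-fac} we deform and invert the factored equation. The expansion and the law \eqref{intro-law} are derived in Section~\ref{sec-main}, and genericity is proved in Section~\ref{sec-local}. An explicit computation is placed in Appendix~\ref{app}.

\section{The set-up}\label{sec-setup}

We use Jacobi coordinates $X=(x,y)\in\R^6$, where $x$ is the relative position of a pair, normalized so that $H_0=-\Delta_x-\Delta_y$. The dual variables are $(p,q)$. Permutations of the particles act through the group generated by $(x,y)\mapsto(-x,y)$ and the rotation
\begin{equation}\label{rot}
(x,y)\mapsto\bigl(-\tfrac12x-\tfrac{\sqrt3}2y,\ \tfrac{\sqrt3}2x-\tfrac12y\bigr).
\end{equation}
Let $\mathcal H\subset L^2(\R^6)$ be the space of invariant functions. The operator $H$ on $\mathcal H$ is defined by the form $\|\nabla\Psi\|^2+3\ip\Psi{(W\otimes1)\Psi}$. All two-body operators act on \emph{even} functions of $x$. We write $H^{k,s}=\jap x^{-s}H^k$.

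\begin{assumption}\label{ass}
The operator $W$ is symmetric, and the following conditions hold.
\begin{enumerate}
\item[(1)] For some $b>0$ the operator $e^{b\jap x}We^{b\jap x}\colon H^1\to H^{-1}$ is compact.
\item[(2)] The solutions of $h\psi=0$ in $H^{1,-1}$ are the multiples of one function $\psi_0\notin L^2$.
\item[(3)] The operator $h$ has at least one negative eigenvalue.
\end{enumerate}
\end{assumption}

Condition (1) holds for $h=(-i\nabla-A)^2+V$ if $V$ is even, $A$ is odd, and both are $\cO(e^{-3b|x|})$. One may add finite rank terms with exponentially decaying kernels. We denote the negative eigenvalues of $h$ by $-k_1^2\leq\dots\leq-k_N^2$, $k_j>0$, and orthonormal eigenfunctions by $\psi_1,\dots,\psi_N$.

The next lemma is the factorization of \cite[Section~7]{JKo}, with exponential weights.

\begin{lem}\label{lem-fac}
There are a Hilbert space $\K$, a self-adjoint and unitary operator $U$ on $\K$, and an operator $w$ such that $we^{b\jap x}\colon H^1\to\K$ is compact and $W=w^*Uw$.
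\end{lem}

\begin{proof}
The operator $\widetilde W=(1-\Delta)^{-1/2}e^{b\jap x}We^{b\jap x}(1-\Delta)^{-1/2}$ is compact and self-adjoint. Take $w=|\widetilde W|^{1/2}(1-\Delta)^{1/2}e^{-b\jap x}$ and $U=\operatorname{sgn}\widetilde W$, with $\operatorname{sgn}0=1$.
\end{proof}

Any factorization with these properties may be used below.

\section{Properties of the two-body and zero-range operators}\label{sec-two}

Let $r_0(\lambda)$ be the operator with kernel $e^{-\lambda|x-x'|}/(4\pi|x-x'|)$, and put
\[
M(\lambda)=U+wr_0(\lambda)w^*,\qquad v(p)=(4\pi)^{-1/2}\,w\cos(p\cdot x)\in\K.
\]
The function $M$ is holomorphic for $\re\lambda>-b$, and $M(\lambda)^*=M(\bar\lambda)$. The operator $M(\lambda)-U$ is compact, and it tends to zero as $\lambda\to\infty$ with $|\arg\lambda|\leq\frac\pi4$. So $M^{-1}$ is meromorphic and $N$ is finite. For $\re\lambda>0$ the resolvent equation gives
\begin{equation}\label{poles}
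M(\lambda)^{-1}=U-Uw(h+\lambda^2)^{-1}w^*U=-\sum_{j=1}^N\frac{\kb{f_j}{f_j}}{\lambda^2-k_j^2}+\text{holomorphic},
\end{equation}
where $f_j=Uw\psi_j$. The function $v$ is even and holomorphic for $|\im p|<b$. For $|\im p|\leq b/2$ and $|p_0|\leq b/2$ we have, using Plancherel's theorem,
\begin{equation}\label{v-bound}
\|v(p)\|\lesssim\jap p,\qquad\int_{\R^3+ip_0}|\ip g{v(p)}|^2\jap p^{-2}\,dp\lesssim\|g\|^2,\quad g\in\K.
\end{equation}

\begin{lem}\label{lem-two}
The kernel of $M(0)$ is spanned by $f=Uw\psi_0$, and $\psi_0$ can be normalized by $\ip{v(0)}f=1$. Let $\K'=v(0)^\perp$, and define the isomorphism $J\colon\C\oplus\K'\to\K$ by $J(\xi,\eta)=\xi f+\eta$. Then
\begin{equation}\label{taylor}
J^*M(\lambda)J=(-\lambda)\oplus M'+\cO(\lambda^2),\qquad J^*v(p)=(1,0)+\cO(|p|^2),
\end{equation}
where $M'$ is self-adjoint and invertible on $\K'$.
\end{lem}

\begin{proof}
As in \cite[Section~4]{JKo}, the maps $\psi\mapsto Uw\psi$ and $g\mapsto-r_0(0)w^*g$ are mutually inverse between the solutions of $h\psi=0$ and $\ker M(0)$. The Fourier transform of $\psi_0$ is a multiple of $\ip{v(p)}f/p^2$. It would lie in $L^2$ if $\ip{v(0)}f$ vanished. Taylor expansion gives $M(\lambda)=M(0)-\lambda\kb{v(0)}{v(0)}+\cO(\lambda^2)$, and hence \eqref{taylor} with $M'$ the compression of $M(0)$ to $\K'$. This compression is Fredholm of index zero. If $M'\eta=0$, then $M(0)\eta=cv(0)$, and pairing with $f$ gives $c=0$. So $\eta\in\K'\cap\C f=\{0\}$.
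\end{proof}

Let $Q(q,q')=q\cdot q+q\cdot q'+q'\cdot q'$ and $c_0=2/(\sqrt3\pi^2)$. The zero-range operator acts on scalar functions of $q\in\R^3$, and is given by
\[
\Gamma(\kappa)=\sqrt{q^2+\kappa^2}-K^0_\kappa,\qquad K^0_\kappa(q,q')=\frac{c_0}{Q(q,q')+\frac34\kappa^2}.
\]
Put $\sK=|q|^{-1/2}K^0_0|q|^{-1/2}$ and $L^2_a=|q|^aL^2(\R^3)$. By the Schur test $\sK$ is bounded on $L^2_a$ for $|a|<1$. If $Y_\ell$ is a spherical harmonic of degree $\ell$ and $|\im s|<1$, then $\sK$ multiplies $|q|^{-3/2+is}Y_\ell$ by a number $\tau_\ell(s)$. The following lemma is proved in Appendix~\ref{app}.

\begin{lem}\label{lem-symbol}
The functions $\tau_\ell$ extend meromorphically to $|\im s|\leq\frac65$. In this strip $|\tau_\ell|\leq0.85$ for $\ell\geq1$. The function $\tau_0$ has poles at $\pm i$ and tends to zero at infinity. The only zeros of $1-\tau_0$ in the strip are $\pm s_0$, and $\beta_0:=-4\pi\tau_0'(s_0)>0$.
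\end{lem}

For $c=(c_+,c_-)\in\C^2$ and $\lambda\in\Lambda$ let
\[
\xi_c(\lambda)=c_+\lambda^{-2+is_0}+c_-\lambda^{-2-is_0}.
\]
Then $\Gamma(0)\xi_c(|q|)=0$. Let $B$ be the unit ball of $\R^3$.

\begin{lem}\label{lem-mellin}
\
\begin{enumerate}
\item[\rm(1)] The operator $1-\sK$ is invertible on $L^2_{\pm1/2}$.
\item[\rm(2)] If $u\in L^2_{\mp1/2}$ and $(1-\sK)u\in L^2_{\pm1/2}$, then $u-|q|^{1/2}\xi_c\in L^2_{\pm1/2}$ for some $c$.
\item[\rm(3)] If $u\in L^2_{1/2}$ and $(1-\sK)u-C|q|^{-1/2}1_B\in L^2_{6/5}$ for a constant $C$, then $u\in L^2_{6/5}$.
\item[\rm(4)] For every $r>0$,
\begin{equation}\label{green}
\iint_{|q|>r>|q'|}K^0_0(q,q')\bigl[\xi_{c'}(|q|)\xi_c(|q'|)-\xi_c(|q|)\xi_{c'}(|q'|)\bigr]dq\,dq'
=-i\beta_0(c_+c'_--c_-c'_+).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
The Mellin transform maps $L^2_a$ onto $L^2$ of the line $\im s=-a$. It maps $L^2_a\cap L^2_{a'}$ onto the Hardy space of the strip between the two lines. Division by $1-\tau_\ell$ gives (1). It also gives (2), where $\xi_c$ comes from the residues at $\pm s_0$. In (3) the transform of $|q|^{-1/2}1_B$ is a multiple of $(s+i)^{-1}$, and this pole is cancelled by the zero of $(1-\tau_0)^{-1}$.

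On radial functions, and in the variable $t=\log|q|$, the operator $\sK$ is the convolution with an even function $k(t)=\cO(e^{-|t|})$ whose Fourier transform is $\tau_0$. In \eqref{green} the terms with equal exponents cancel. The coefficient of $c_+c'_--c_-c'_+$ is $-8\pi i\int_0^\infty tk(t)\sin(s_0t)\,dt=4\pi i\tau_0'(s_0)$.
\end{proof}

\section{The factored resolvent equation}\label{sec-fac}

Let $\mathcal F_y$ be the unitary Fourier transform in $y$, and let $\mathbf w=\sqrt3\,w\mathcal F_y$, restricted to $\mathcal H$. Then $H=H_0+\mathbf w^*U\mathbf w$. With $R_0(\kappa)=(H_0+\kappa^2)^{-1}$ we have, for $\im z>0$,
\[
R(\kappa)=R_0(\kappa)-R_0(\kappa)\mathbf w^*\MM(\kappa)^{-1}\mathbf wR_0(\kappa),\qquad\MM(\kappa)=U+\mathbf wR_0(\kappa)\mathbf w^*.
\]
The adjoint $\mathbf w^*$ contains the average over the three powers of \eqref{rot}. In the two nontrivial terms we substitute $q'=\pm\frac{\sqrt3}2p-\frac12q$, so that $p^2+q^2=\frac43Q(q,q')$. We state the result in a notation suited to complex momenta. Write $\zeta=\lambda\omega$ with $\omega\in\mathbb S^2$, and put $d\zeta=\lambda^2d\lambda\,d\omega$ and $\mu=\sqrt{\lambda^2+\kappa^2}$. Then $\MM(\kappa)=M(\mu)+K_\kappa$, where $K_\kappa$ has the kernel
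\begin{equation}\label{kernel}
K_\kappa(\zeta,\zeta')=K^0_\kappa(\zeta,\zeta')\,\kb{v(p)}{v(\bar p')},\qquad p=\frac{\zeta+2\zeta'}{\sqrt3},\quad p'=\frac{2\zeta+\zeta'}{\sqrt3}.
\end{equation}
For $F,F'\in e^{-2b|X|}\mathcal H$ we obtain, with $\Sigma=\R^3$,
\begin{equation}\label{res-formula}
\ip{F'}{R(\kappa)F}=\ip{F'}{R_0(\kappa)F}-\int_\Sigma\ip{g_{F'}(\bar\kappa,\bar\zeta)}{(\MM(\kappa)^{-1}g_F(\kappa,\cdot))(\zeta)}\,d\zeta.
\end{equation}
Here $g_F(\kappa,\zeta)=\sqrt3\,wr_0(\mu)(\mathcal F_yF)(\cdot,\zeta)$ is holomorphic in $\mu$ and $\zeta$, for $\re\mu>-b$ and $|\im\zeta|<b$.

\subsection{Deformation of the contour}

Fix $r_1<b/10$ such that $M(\lambda)$ is invertible for $0<|\lambda|\leq2r_1$, and fix $r_2>k_1$. Choose a smooth function $\vartheta_0$ which is negative on $(r_1,r_2)$, vanishes elsewhere, and satisfies $|\vartheta_0|\leq r_1/(20r_2)$. Choose a smooth $\chi\colon[0,\infty)\to[0,1]$ with support in $[0,r_1)$ and equal to one near zero. For $\theta\in\R$ put $\vartheta_\theta=\vartheta_0+\theta\chi$, and let $\Sigma_\theta$ be the contour
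\[
\zeta=e^{i\vartheta_\theta(|q|)}q,\qquad\lambda=e^{i\vartheta_\theta(|q|)}|q|\in\Lambda,\qquad q\in\R^3\setminus\{0\}.
\]
Thus $\lambda$ leaves the origin in the direction $\theta$, passes below $k_1,\dots,k_N$, and is real near infinity. Functions on a contour are regarded as functions of $q$.

We fix $\Theta>0$ and assume $|\theta|\leq\Theta$. Constants may depend on $\Theta$. Let
\[
\Omega_\theta=\{\lambda\in\Lambda:\ |\arg\lambda-\vartheta_\theta(|\lambda|)|\leq\tfrac1{10},\ |\im\lambda|\leq b/4\}.
\]
The contours $\Sigma_{\theta'}$ with $|\theta'-\theta|\leq\frac1{10}$ lie in $\Omega_\theta$. The contour $\R^3$ and the conjugate contour $\overline\Sigma_0$ lie in $\Omega_0$. No other contours will be used. In this section either $\kappa=0$, or $\kappa\in\Omega_\theta$ and $|\kappa|$ is small. The branch of $\mu$ is the one which equals $\lambda$ for $\kappa=0$.

We call the restriction of a kernel to $B\times B$ its \emph{inner part}, and the rest its \emph{outer part}. For a weight $n$ let $[n]=\|n\|_{L^2(B)}+\|n\|_{L^\infty(B^c)}$.

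\begin{lem}\label{lem-kernel}
Let $\lambda,\lambda'\in\Omega_\theta$, $r=|\lambda|$ and $r'=|\lambda'|$.
\begin{enumerate}
\item[\rm(1)] We have $|Q(\zeta,\zeta')+\frac34\kappa^2|\gtrsim r^2+r'^2+|\kappa|^2$.
\item[\rm(2)] For $r,r'<1$ we have $J^*K_\kappa J=K^0_\kappa\oplus0+E_\kappa$, where
\[
\|E_\kappa\|\lesssim1,\qquad\|E_\kappa-E_0\|\lesssim|\kappa|(r+r')^{-1},\qquad\|\nabla_\zeta E_0\|\lesssim(r+r')^{-1}.
\]
\item[\rm(3)] The outer part of $nK_\kappa n'$ is compact on $L^2$, with norm $\lesssim[n][n']$. If $\phi\in L^2$ vanishes on $B$, then $K_\kappa\phi$ is bounded and holomorphic in $\zeta$, also near $\zeta=0$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $Q=(\lambda+e^{it}\lambda')(\lambda+e^{-it}\lambda')$, where $2\cos t=\omega\cdot\omega'$ and $t\in[\frac\pi3,\frac{2\pi}3]$. If $r/r'$ is close to one, then $|\arg\lambda-\arg\lambda'|\leq\frac12$, and both factors have modulus $\gtrsim r+r'$. Otherwise their moduli are at least $|r-r'|\gtrsim r+r'$. For small $\kappa$ this proves (1), unless $r$ and $r'$ both lie in the interval around zero where $\chi=1$. In that case the ar\-gu\-ments of $\lambda,\lambda',\kappa$ are within $\frac1{10}$ of $\theta$. So $e^{-2i\theta}(Q+\frac34\kappa^2)$ differs by at most $\frac3{10}(r^2+r'^2+|\kappa|^2)$ from a real number which is at least $\frac12(r^2+r'^2+|\kappa|^2)$.

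By \eqref{taylor}, $E_\kappa$ is the product of $K^0_\kappa$ and a holomorphic function of $(\zeta,\zeta')$ which vanishes to second order at the origin. This gives (2).

On the outer region $\jap p\jap{p'}|K^0_\kappa|\lesssim1$. Hence the form of the outer part is bounded by a constant times
\[
\iint n(q)\,n'(q')\,\frac{|\ip{\phi(q)}{v(p)}|}{\jap p}\,\frac{|\ip{v(\bar p')}{\phi'(q')}|}{\jap{p'}}\,dq\,dq'.
\]
On $B^c\times B^c$ use the Cauchy--Schwarz inequality and the second bound in \eqref{v-bound} for both quotients. On $B\times B^c$ attach $n$ to the last quotient and use the first bound in \eqref{v-bound} for it. The region $B^c\times B$ is symmetric. The same estimate at fixed $\zeta$ gives the last assertion. The constants are proportional to the norm of $we^{b\jap x}$ in each factor $v$. We can approximate $w$ in this norm by finite rank operators for which $v$ decreases rapidly. The kernel is then Hilbert--Schmidt, and compactness follows.
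\end{proof}

The lemma remains true if $\zeta$ is moved in $\C^3$ by a small multiple of $\min(r,1)$. In that case we put $\lambda=\sqrt{\zeta\cdot\zeta}$.

We consider the equation $\MM(\kappa)\phi=g$ on a contour. The datum $g$ is always square integrable, and holomorphic and bounded on the complex set just described. By a \emph{solution} we mean $\phi\in L^2$ if $\kappa\neq0$. If $\kappa=0$, we require $\phi-1_B\xi_cf\in L^2$ for some $c=c(\phi)\in\C^2$.

\begin{lem}\label{lem-contour}
Every solution extends meromorphically to $\lambda\in\Omega_\theta$ by
\begin{equation}\label{extension}
\phi=M(\mu)^{-1}(g-K_\kappa\phi).
\end{equation}
If $\kappa=0$, then as $\lambda\to0$
\begin{equation}\label{pointwise}
\phi=\xi f+\eta,\qquad\partial_\zeta^\alpha(\xi-\xi_c)=\cO(|\lambda|^{-3/2-|\alpha|}),\qquad\partial^\alpha_\zeta\eta=\cO(|\lambda|^{-|\alpha|}).
\end{equation}
If $\phi$ has no pole between the given contour and a second contour in $\Omega_\theta$, then it is a solution on the second contour, with the same $c$ if $\kappa=0$.
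\end{lem}

\begin{proof}
The function $K_\kappa\phi$ is holomorphic by Lemma~\ref{lem-kernel}. Let $\kappa=0$. By analytic continuation, the integral of $K^0_0(\zeta,\cdot)\xi_c$ over $e^{i\theta}\R^3$ equals $\lambda\xi_c(\lambda)$. The $L^2$-norm of $K^0_0(\zeta,\cdot)$ is $\cO(|\lambda|^{-1/2})$. Since $\phi$ is integrable on $B$, Lemma~\ref{lem-kernel} gives
\[
J^*(g-K_0\phi)=\bigl(-\lambda\xi_c+\cO(|\lambda|^{-1/2}),\ \cO(1)\bigr).
\]
By \eqref{taylor}, the matrix $(J^*MJ)^{-1}$ has diagonal entries $-\lambda^{-1}+\cO(1)$ and $\cO(1)$, and off-diagonal entries $\cO(\lambda)$. This proves \eqref{pointwise} for $\alpha=0$, and Cauchy's estimates give the rest. The last claim is Cauchy's theorem in $\lambda'$ at fixed $\omega'$. The origin does not contribute, since $\lambda'^2\phi$ is bounded there.
\end{proof}

Let $\phi$ solve $\MM(0)\phi=0$ on $\Sigma_0$. By \eqref{poles} and \eqref{extension}, its singular part near $\lambda=k_1,\dots,k_N$ is
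\begin{equation}\label{amplitude}
\sum_j\frac{\alpha_j(\omega)f_j}{\lambda^2-k_j^2},\qquad\alpha_j(\omega)=\ip{f_j}{(K_0\phi)(k_j\omega)}.
\end{equation}
The functions $\alpha_j$ are real analytic on $\mathbb S^2$. They are the amplitudes of the outgoing waves in the two-cluster channels.

\begin{prop}\label{prop-flux}
Every solution of $\MM(0)\phi=0$ on $\Sigma_0$ satisfies
\begin{equation}\label{flux}
\beta_0\bigl(|c_+|^2-|c_-|^2\bigr)=\pi\sum_{j=1}^Nk_j\|\alpha_j\|^2_{L^2(\mathbb S^2)}.
\end{equation}
The solutions with $c=0$ correspond bijectively to the elements $\Psi\in\ker H$, by analytic continuation of $U\mathbf w\Psi$.
\end{prop}

\begin{proof}
For small $r$ let $I_r$ be the integral of $\ip{\phi(\bar\zeta)}{(K_0\phi)(\zeta)}$ over $\overline\Sigma_0\cap\{|q|>r\}$. Write it as a double integral. Since $K_0(\zeta,\zeta')^*=K_0(\bar\zeta',\bar\zeta)$, the part with $|q'|>r$ is real. In the part with $|q'|<r$ we can replace $K_0$ by $K^0_0$ and $\phi$ by $\xi_c$. The error is $\cO(r^{1/2})$, by Lemma~\ref{lem-kernel} and \eqref{pointwise}. So \eqref{green} gives
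\[
I_r-\bar I_r\to-i\beta_0(|c_+|^2-|c_-|^2).
\]
On the other hand, $I_r$ and $\bar I_r$ are the integrals of $-\ip{(K_0\phi)(\bar\zeta)}{M(\lambda)^{-1}(K_0\phi)(\zeta)}$ over the parts $|q|>r$ of $\overline\Sigma_0$ and $\Sigma_0$, respectively. By \eqref{poles} and the residue theorem, their difference is $-\pi i\sum k_j\|\alpha_j\|^2$. This proves \eqref{flux}.

Let $c=0$. Then all $\alpha_j$ vanish, so $\phi$ is a solution on $\R^3$. Moreover, $\xi=\cO(|q|^{-3/2})$ and $\eta=\cO(1)$. The first component of $J^*\MM(0)\phi=0$ gives
\[
\Gamma(0)(1_B\xi)=C+\cO(|q|^{1/2})\quad\text{on $B$}.
\]
Indeed, the remainder in \eqref{taylor} contributes $\cO(|q|^{1/2})$, and by Lemma~\ref{lem-kernel} the kernel $E_0$ and the outer part contribute Lipschitz functions. Outside $B$ the left-hand side is $\cO(|q|^{-2})$. Lemma~\ref{lem-mellin}(3) now shows that $|q|^{1/2}1_B\xi\in L^2_{6/5}$, and hence $|q|^{-1/2}\phi\in L^2$. By \eqref{v-bound}, $\|r_0(|q|)w^*\|\lesssim|q|^{-1/2}$ on $B$. It follows that $\Psi=-H_0^{-1}\mathbf w^*\phi\in H^1(\R^6)$. The equation says that $\phi=U\mathbf w\Psi$, and so $H\Psi=0$.

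Conversely, let $\Psi\in\ker H$ and $\phi=U\mathbf w\Psi\in L^2$. Then $\Psi=-H_0^{-1}\mathbf w^*\phi$, so $\phi$ is a solution on $\R^3$. Being square integrable, it has no poles at the $k_j$, and it is a solution on $\Sigma_0$.
\end{proof}

\subsection{The two limiting problems}

Let $\kappa_0=\eps e^{i\theta}$ with $\eps$ small, and let $\kappa$ vary in the disc
\[
\mathbb D(\kappa_0)=\{|\kappa/\kappa_0-1|<\delta\}.
\]
The absolute constant $\delta\leq\frac1{100}$ is fixed in the proof of Proposition~\ref{prop-iso}. On $\cL=L^2(\R^3;\C\oplus\K')$ put $Z_\eps=\max(\min(|q|,1),\eps)^{-1/2}\oplus1$. With $\MM$ taken on $\Sigma_\theta$, define
\begin{align*}
T&=-(e^{-i\theta}\oplus1)\,Z_\eps J^*\MM(\kappa)JZ_\eps,\\
T_\ze&=-(e^{-i\theta}\oplus1)\,Z_0J^*\MM(0)JZ_0,\\
T_\zr&=\max(|q|,\eps)^{-1/2}\,\Gamma(e^{-i\theta}\kappa)\,\max(|q|,\eps)^{-1/2}\oplus(-M'),\\
T_\zh&=(1-\sK)\oplus(-M').
\end{align*}
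The subscripts stand for zero energy, zero range and homogeneous. The functions $e_c=(|q|^{1/2}\xi_c(e^{i\theta}|q|),0)$ satisfy $T_\zh e_c=0$. Let
\[
m_\ze=\min(|q|,1)^{1/2},\quad m_\zr=\min(\eps/|q|,1)^{1/2},\quad1_\ze=1_{\{|q|<1\}},\quad1_\zr=1_{\{|q|>\eps\}}.
\]
For $\bullet\in\{\ze,\zr\}$ we use the spaces
\[
\X^\pm_\bullet=m_\bullet^{\pm1}\cL,\qquad\X_\bullet=\{u=u_0+1_\bullet e_c:\ u_0\in\X_\bullet^+,\ c\in\C^2\}.
\]
The norm in $\X_\bullet$ is $\|u_0\|_{\X^+_\bullet}+|c|$, and we write $c=c(u)$.

\begin{lem}\label{lem-compare}
The operators $A_\bullet=T_\bullet-T_\zh$ are uniformly bounded from $\X^-_\bullet$ to $\X^+_\bullet$, and
\begin{equation}\label{compare}
\|T-T_\zh-A_\ze-A_\zr\|_{\cL\to\cL}\lesssim\eps.
\end{equation}
\end{lem}

\begin{proof}
Near the origin, homogeneity gives $e^{-i\theta}\mu=(q^2+e^{-2i\theta}\kappa^2)^{1/2}$ and
\[
e^{-i\theta}K^0_\kappa(\zeta,\zeta')\,d\zeta'=K^0_{e^{-i\theta}\kappa}(q,q')\,dq'.
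\]
On the rest of $B\times B$ both kernels are bounded and Lipschitz in $\kappa^2$. So their difference can be included in $E_\kappa$.

The multiplicative part of $A_\ze$ is $\cO(m_\ze^2)$, by \eqref{taylor}. The inner part of the kernel of $m_\ze^{-1}A_\ze m_\ze^{-1}$ is $\cO(|q|^{-1}|q'|^{-1})$, which is Hilbert--Schmidt. The outer part coming from $T_\ze$ is covered by Lemma~\ref{lem-kernel}(3). The outer part coming from $\sK$ is a bounded operator on $B^c\times B^c$, and is $\cO(|q|^{-1}|q'|^{-5/2})$ on $B\times B^c$.

For $A_\zr$ we may take $\eps=1$, by a dilation. The multiplicative part is $\cO(m_\zr^4)$, and the inner part is a bounded operator. The kernel of $m_\zr^{-1}A_\zr m_\zr^{-1}$ is $\cO(|q|^{-1/2}|q'|^{-2})$ on $B\times B^c$ and $\cO((|q|+|q'|)^{-4})$ on $B^c\times B^c$. Both are Hilbert--Schmidt.

Write the operator in \eqref{compare} as $(T-T_\zr)-(T_\ze-T_\zh)$ on $B\times B$, and as $(T-T_\ze)-(T_\zr-T_\zh)$ elsewhere. In the kernels we first replace $\kappa$ by zero. This costs $\cO(\eps)$ in the inner part, by Lemma~\ref{lem-kernel}(2). It costs $\cO(\eps^2)$ in the outer parts, where the denominators change by a relative amount $\cO(\eps^2)$. Next we replace $\eps$ by zero in the weights. This costs $\cO(\eps)$, because $\|Z_\eps-Z_0\|_{L^2(B)}\lesssim\eps$. For the multiplicative part, note that for $|q|<\eps$ both weighted remainders from \eqref{taylor} are $\cO(\eps)$. For $|q|>\eps$ the unweighted remainders differ by $\cO(\eps^2)$.
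\end{proof}

\begin{lem}\label{lem-fred}
The operator $T_\bullet\colon\X_\bullet\to\X^+_\bullet$ is Fredholm of index one. Moreover,
\begin{equation}\label{regularity}
\X_\bullet=\{u\in\X^-_\bullet:\ T_\bullet u\in\X^+_\bullet\}.
\end{equation}
\end{lem}

\begin{proof}
In \eqref{regularity} we may replace $T_\bullet$ by $T_\zh$, by Lemma~\ref{lem-compare}. The inclusion $\supset$ then follows from Lemma~\ref{lem-mellin}(2), applied to the first component of $1_\bullet u$. For the other inclusion, $T_\zh1_Be_c=-T_\zh1_{B^c}e_c$ is $\cO(|q|^{-1/2})$ on $B$ and $\cO(|q|^{-5/2})$ on $B^c$.

Let $D$ be the multiplicative part of $T_\bullet$. It is boundedly invertible and equals $1\oplus(-M')+\cO(m_\bullet^2)$. The kernel $m_\bullet^21_\bullet\sK1_\bullet$ is Hilbert--Schmidt on $\X^\pm_\bullet$. Together with the preceding proof, this shows that on $\X^\pm_\bullet$
\[
D^{-1}T_\bullet=(1-1_\bullet\sK1_\bullet)\oplus1+\text{compact}.
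\]
The commutator $[\sK,1_\bullet]$ is Hilbert--Schmidt on $L^2_{\pm1/2}$. Hence $1-1_\bullet\sK1_\bullet$ is Fredholm on both spaces, by Lemma~\ref{lem-mellin}(1). As it is symmetric, the indices $i_\pm$ of $T_\bullet$ on $\X^\pm_\bullet$ satisfy $i_-=-i_+$.

The index of $T_\bullet\colon\X_\bullet\to\X^+_\bullet$ is $i_++2$. By \eqref{regularity} and the density of $\X^+_\bullet$ in $\X^-_\bullet$, this map has the same kernel and cokernel as $T_\bullet$ on $\X^-_\bullet$. So $i_++2=i_-=1$.
\end{proof}

By \eqref{regularity}, the solutions $\phi$ at $\kappa=0$ are exactly the functions $JZ_0u$, where $u\in\X_\ze$ solves the corresponding equation for $T_\ze$.

\begin{prop}\label{prop-iso}
Assume $\ker H=\{0\}$. Then $u\mapsto(T_\bullet u,c_+(u))$ is an isomorphism from $\X_\bullet$ onto $\X^+_\bullet\oplus\C$, with uniformly bounded inverse. The null vectors $u^*_\bullet$ of $T_\bullet$ with $c_+=1$ satisfy
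\begin{equation}\label{sigma-def}
c_-(u^*_\zr)=\gamma\kappa^{2is_0},\qquad c_-(u^*_\ze)=\gamma\varsigma.
\end{equation}
Here $\gamma$ is an absolute constant with $|\gamma|=1$, the number $\varsigma$ does not depend on $\theta$, and $|\varsigma|\leq1$.
\end{prop}

\begin{proof}
The index of the map is zero, so injectivity implies bijectivity. Consider $T_\ze$. Finitely many applications of Lemma~\ref{lem-contour} carry a null vector from $\Sigma_\theta$ to $\Sigma_0$ without changing $c$. By Proposition~\ref{prop-flux} we have $|c_-|\leq|c_+|$, and $c_+=0$ forces the vector to vanish. The bound on the inverse is uniform by continuity in $\theta$.

For $T_\zr$ take first $\theta=0$ and $\kappa=\eps=1$. A null vector with $c=0$ gives $\xi\in\jap q^{-1}L^2$ with $\Gamma(1)\xi=0$. Then $\Gamma(k)\xi(\cdot/k)=0$ for all $k>0$, and hence $\ip{\xi(\cdot/k)}{(\Gamma(k)-\Gamma(1))\xi}=0$. Divide by $k^2-1$ and let $k\to1$. Since $\int(Q+\frac34)^{-2}dq'=2\pi^2/(\sqrt3\jap q)$, and since $Q$ is symmetric in $q$, $q'$ and $-q-q'$, the result is
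\[
\frac{c_0}8\iint\frac{|\xi(q)+\xi(q')+\xi(-q-q')|^2}{(Q+\frac34)^2}\,dq\,dq'=0.
\]
For almost every $q$ the constant $\xi(q)$ is therefore a square integrable function of $q'$. So $\xi=0$. As $T_\zr$ is symmetric, it is surjective on $\X_\zr^-$, and its kernel is one-dimensional. The kernel is invariant under complex conjugation, so $|c_+|=|c_-|\neq0$ for a spanning vector. This defines $\gamma$.

The map remains an isomorphism for $|\kappa-1|\leq\delta$ if $\delta$ is small. For real $\kappa$ scaling gives $c_-=\gamma\kappa^{2is_0}$, and this extends to complex $\kappa$ by analyticity. General $\eps$ and $\theta$ are obtained by a dilation and the substitution $\lambda=e^{i\theta}|q|$ in $\xi_c$.
\end{proof}

We write $\phi_*=JZ_0u^*_\ze$. From now on $\alpha_j$ denotes the amplitudes \eqref{amplitude} of $\phi_*$.

\begin{prop}\label{prop-glue}
Assume $\ker H=\{0\}$, and let $\eps$ be small. There is a holomorphic function
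\[
d(\kappa)=\gamma(\kappa^{2is_0}-\varsigma)+\cO(\eps^{1/2})
\]
on $\mathbb D(\kappa_0)$ such that $T$ is invertible where $d\neq0$. Moreover, $T^{-1}=P_0+P_1/d$, with $P_0,P_1$ holomorphic and $\operatorname{rank}P_1\leq1$. If $g\in\X^+_\ze$, and if $T_\ze u=g$ with $c_+(u)=0$, then
\begin{equation}\label{T-inverse}
T^{-1}g=u+\frac{c_-(u)\,u^*_\ze+\cO(\eps^{1/2}\|g\|_{\X_\ze^+})}{d(\kappa)}\quad\text{in $\X^-_\ze$}.
\end{equation}
\end{prop}

\begin{proof}
Let $u_\ze\in\X_\ze$ and $u_\zr\in\X_\zr$ have norm at most one and the same $c$. Put
\[
u_\ze\#u_\zr=u_\ze+u_\zr-e_c.
\]
This function has norm $\cO(|\log\eps|^{1/2})$ in $\cL$. Since $m_\ze m_\zr\leq\eps^{1/2}$, we have
\begin{equation}\label{tails}
\|u_\zr-e_c\|_{\X^-_\ze}+\|u_\ze-e_c\|_{\X^-_\zr}\lesssim\eps^{1/2}.
\end{equation}
Furthermore,
\begin{align*}
T(u_\ze\#u_\zr)={}&T_\ze u_\ze+T_\zr u_\zr+A_\ze(u_\zr-e_c)+A_\zr(u_\ze-e_c)\\
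&+(T-T_\zh-A_\ze-A_\zr)(u_\ze\#u_\zr).
\end{align*}
Let $\mathcal Y=\X^+_\ze\times\X^+_\zr$. Cutting at $|q|=\eps^{1/2}$ writes any element of $\cL$ as the sum of a pair in $\mathcal Y$, at the cost of a factor $\eps^{-1/4}$ in norm. By Lemma~\ref{lem-compare} and \eqref{tails}, the last three terms above are therefore the sum of a pair of norm $\cO(\eps^{1/2})$ in $\mathcal Y$. This pair is linear in $(u_\ze,u_\zr)$ and holomorphic in $\kappa$.

Let $u_\circ=1_\ze e_{(0,1)}$ and $g_\circ=T_\ze u_\circ$. Given $\mathbf g=(g_\ze,g_\zr)\in\mathcal Y$, solve $T_\bullet u_\bullet=g_\bullet$ with $c_+(u_\bullet)=0$, and put $t=c_-(u_\zr)-c_-(u_\ze)$. Then $T$ maps $(u_\ze+tu_\circ)\#u_\zr$ to $g_\ze+g_\zr+tg_\circ$, up to an error pair of norm $\cO(\eps^{1/2}\|\mathbf g\|)$. A Neumann series in $\mathcal Y$ removes the error. We obtain linear maps $\mathsf u$ and $\mathsf t$, holomorphic in $\kappa$, with
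\[
T\mathsf u(\mathbf g)=g_\ze+g_\zr+\mathsf t(\mathbf g)g_\circ.
\]
By \eqref{tails} they satisfy $\mathsf t=t+\cO(\eps^{1/2}\|\mathbf g\|)$, and $\mathsf u=u_\ze+tu_\circ+\cO(\eps^{1/2}\|\mathbf g\|)$ in $\X^-_\ze$.

Let $d_0=\gamma(\kappa^{2is_0}-\varsigma)$. By \eqref{sigma-def} we can form $(u^*_\ze+d_0u_\circ)\#u^*_\zr$. Subtracting $\mathsf u$ of its error pair, we obtain $\mathsf u_*\in\cL$ and $d$ with
\[
T\mathsf u_*=d\,g_\circ,\qquad d=d_0+\cO(\eps^{1/2}),\qquad\mathsf u_*=u^*_\ze+d\,u_\circ+\cO(\eps^{1/2})\ \text{ in $\X^-_\ze$}.
\]
If $d\neq0$, then $T$ maps $\mathsf u(\mathbf g)-\mathsf t(\mathbf g)\mathsf u_*/d$ to $g_\ze+g_\zr$, so $T$ is surjective. It has index zero, because $M(\mu)$ is boundedly invertible and $K_\kappa$ is compact for $\kappa\neq0$. Hence $T$ is invertible, and its inverse has the stated form. The choice $\mathbf g=(g,0)$ gives \eqref{T-inverse}.
\end{proof}

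\section{Main results}\label{sec-main}

Let $\mathcal R(\kappa)=e^{-2b|X|}R(\kappa)e^{-2b|X|}$. This bounded operator on $\mathcal H$ is initially defined for $-\frac\pi2<\arg\kappa<0$.

\begin{thm}\label{thm-exp}
Suppose that Assumption~\ref{ass} holds and that zero is not an eigenvalue of $H$. Then there are $\varsigma\in\C$, a bounded operator $F_0$, and an operator $F_1$ of rank one with the following property. For every $\Theta>\frac\pi2$ there is $\eps_0>0$ such that $\mathcal R$ continues meromorphically to $\{\kappa\in\Lambda:|\arg\kappa|<\Theta,\ |\kappa|<\eps_0\}$, and
\begin{equation}\label{main-exp}
\mathcal R(\kappa)=F_0+\frac{F_1+\cO(|\kappa|^{1/2})}{\kappa^{2is_0}-\varsigma+\cO(|\kappa|^{1/2})}
\end{equation}
in operator norm, the denominator being scalar. Moreover,
\begin{equation}\label{main-flux}
1-|\varsigma|^2=\frac\pi{\beta_0}\sum_{j=1}^Nk_j\|\alpha_j\|^2_{L^2(\mathbb S^2)}.
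\end{equation}
\end{thm}

\begin{proof}
The kernel of $R_0(\kappa)$ is a Bessel function. Between the weights it continues holomorphically to small $\kappa$ in the sector, and differs by $\cO(|\kappa|)$ from its limit. On $\mathbb D(\kappa_0)$ we define $\mathcal R$ by \eqref{res-formula} with $\Sigma=\Sigma_{\arg\kappa_0}$. This function is meromorphic, by Proposition~\ref{prop-glue}. On overlapping discs the definitions agree, by Lemma~\ref{lem-contour} and Cauchy's theorem, since $0<|\mu|\leq2r_1$ between the two contours. If $\theta=0$ and $\arg\kappa<0$, then $\im\mu^2<0$ between $\R^3$ and $\Sigma_0$. There are again no poles, so we recover the original resolvent. This gives the continuation.

The function $g_F(\kappa,\cdot)$ is bounded on $B$. It differs from $g_F(0,\cdot)$ by $\cO(\eps)$, uniformly on $B$ and in $L^2(B^c)$. Hence
\[
\|Z_\eps J^*g_F(\kappa,\cdot)-Z_0J^*g_F(0,\cdot)\|_{\X^+_\ze}\lesssim\eps^{1/2}\|e^{2b|X|}F\|.
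\]
Let $\phi_F$ be the solution of $\MM(0)\phi_F=g_F(0,\cdot)$ with $c_+=0$. Inserting \eqref{T-inverse} in \eqref{res-formula}, we get \eqref{main-exp}. Apart from the weights, $F_0$ and $F_1$ are given by the forms
\[
\ip{F'}{H_0^{-1}F}-\int_{\Sigma_\theta}\ip{g_{F'}(0,\bar\zeta)}{\phi_F(\zeta)}\,d\zeta,\qquad
-\bar\gamma\,c_-(\phi_F)\int_{\Sigma_\theta}\ip{g_{F'}(0,\bar\zeta)}{\phi_*(\zeta)}\,d\zeta.
\]
They do not depend on $\theta$, by Lemma~\ref{lem-contour}. Equation \eqref{main-flux} is \eqref{flux}.

It remains to show that $F_1\neq0$. Take $\theta=0$ and move the contour up to the real axis. Then $\phi_*$ becomes a distribution, with singularities $(q^2-k_j^2-i0)^{-1}$. The last integral is the pairing of $F'$ with a permutation invariant tempered distribution, whose Fourier transform is a nonzero multiple of
\[
(p^2+q^2)^{-1}\sum_{i=1}^3\ip{v(p_i)}{\phi_*(q_i)}.
\]
Here $(p_i,q_i)$ are the images of $(p,q)$ under the powers of \eqref{rot}. Let $q\to0$ with $p\neq0$ small and fixed. Since $c(\phi_*)\neq0$, one term is unbounded, and the other two are bounded. So the integral is nonzero for some $F'$.

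The arguments of Section~\ref{sec-fac} apply also to $\overline\Sigma_0$, with the opposite sign in \eqref{flux}. They give a null solution $\phi_{\rm in}$ on $\overline\Sigma_0$ with $c_-=1$. Pair it with the equation for $\phi_F$ over $\Sigma_0\cap\{|q|>r\}$, and use \eqref{green} as in the proof of \eqref{flux}. The result is
\[
\int_{\Sigma_0}\ip{\phi_{\rm in}(\bar\zeta)}{g_F(0,\zeta)}\,d\zeta=i\beta_0\,c_-(\phi_F).
\]
The left-hand side is nonzero for some $F$, for the reason just given.
\end{proof}

Since $F_1\neq0$, the expansion determines $\varsigma$. In particular, $\varsigma$ depends neither on the factorization nor on the contour.

\begin{thm}\label{thm-res}
Let the hypotheses of Theorem~\ref{thm-exp} hold.
\begin{enumerate}
\item[\rm(1)] Suppose that $\varsigma=e^{-2\eta_*}\kappa_*^{2is_0}$ with $\eta_*\geq0$ and $\kappa_*>0$, and let $\Theta>\eta_*/s_0$. Then the sufficiently small poles of $\mathcal R$ in $|\arg\kappa|<\Theta$ are simple, have residues of rank one, and form a single sequence
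\[
\kappa_n=\kappa_*\,e^{i\eta_*/s_0}\,e^{-\pi n/s_0}\bigl(1+\cO(e^{-\pi n/(2s_0)})\bigr),\qquad n\geq n_0.
\]
\item[\rm(2)] If $\varsigma=0$, then in each sector $\mathcal R$ has no poles near zero.
\end{enumerate}
\end{thm}

\begin{proof}
By \eqref{main-exp}, a small pole satisfies $|\kappa^{2is_0}-\varsigma|\lesssim|\kappa|^{1/2}$. As $|\kappa^{2is_0}|=e^{-2s_0\arg\kappa}$, this proves (2). In case (1) it shows that the pole lies at relative distance $\cO(|\kappa|^{1/2})$ from one of the points $\kappa^0_n=\kappa_*e^{i\eta_*/s_0}e^{-\pi n/s_0}$. These are the zeros of $\kappa^{2is_0}-\varsigma$, and they are simple. By Rouch\'e's theorem $d$ has exactly one zero in $\mathbb D(\kappa_n^0)$ for large $n$, counted with multiplicity. By Proposition~\ref{prop-glue} it produces at most a simple pole of rank one. The numerator in \eqref{main-exp} does not vanish, so the pole is present.
\end{proof}

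The next statement shows that, for $|\varsigma|<1$, none of the shallow Efimov states survives as an embedded eigenvalue.

\begin{cor}\label{cor-ac}
Let the hypotheses of Theorem~\ref{thm-exp} hold, and let $|\varsigma|<1$. Then the spectrum of $H$ is purely absolutely continuous in a neighborhood of zero. The weighted resolvent is bounded as $z\to0$ in the upper half-plane, but it has no limit.
\end{cor}

\begin{proof}
For $\arg\kappa\leq0$ we have $|\kappa^{2is_0}-\varsigma|\geq1-|\varsigma|$. So $\mathcal R$ is bounded there, and Stone's formula gives absolute continuity. There is no limit because $F_1\neq0$.
\end{proof}

\section{Local potentials}\label{sec-local}

Let $\mathcal V$ be the closure, in the norm $\sup e^{4b|x|}|V(x)|$, either of the real even functions in $C_0^\infty(\R^3)$ or of the real radial ones. Let $\Vr$ be the set of $V\in\mathcal V$ for which $W=V$ satisfies Assumption~\ref{ass}.

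\begin{thm}\label{thm-gen}
The potentials for which $\ker H=\{0\}$ and $0<|\varsigma|<1$ form an open and dense subset of $\Vr$. For each of them, $H$ has infinitely many resonances obeying \eqref{intro-law} with $0<\eta_*<\infty$, and no eigenvalues in a neighborhood of zero.
\end{thm}

We use the factorization
\[
w=\begin{bmatrix}e^{-2b|x|}\\ \frac12e^{2b|x|}V\end{bmatrix},\qquad U=\begin{bmatrix}0&1\\1&0\end{bmatrix}.
\]
Near a point of $\Vr$, the operator $M(0)$ has one simple eigenvalue close to zero. It depends analytically on $V$, and its derivative in the direction $Y$ is $-\|f\|^{-2}\int Y\psi_0^2$. Thus $\Vr$ is a hypersurface in $\mathcal V$, with tangent space $\{\int Y\psi_0^2=0\}$. It is locally a graph in a direction belonging to $C_0^\infty$, so $\Vr\cap C_0^\infty$ is dense in $\Vr$.

The contour $\Sigma_0$ can be kept fixed locally on $\Vr$. After a continuous identification of the spaces $\K'$, the operator $T_\ze$ is norm continuous in $V$. By Lemma~\ref{lem-fred} and Proposition~\ref{prop-flux}, the condition $\ker H=\{0\}$ is therefore open. Where it holds, $\phi_*$, $\varsigma$ and $\alpha_1$ are continuous in $V$. Here we use that the ground state of $h$ is simple, and we take $\psi_1>0$. It remains to prove density.

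\begin{lem}\label{lem-kerH}
The condition $\ker H=\{0\}$ holds on a dense subset of $\Vr$.
\end{lem}

\begin{proof}
Let $Y=\chi(|x|/\rho)-C_\rho\bigl(\chi(|x|/2\rho)-\chi(|x|/\rho)\bigr)$, with $C_\rho$ chosen so that $\int Y\psi_0^2=0$. Since $|x|\psi_0(x)$ has a nonzero limit, $C_\rho\to1$ as $\rho\to\infty$. So $Y\to1$ boundedly. Fix $\rho$ so large that $\ip\Psi{Y(x)\Psi}$ is positive definite on the finite dimensional space $\ker H$.

Let $V_t=V+tY+\cO(t^2)$ be a curve in $\Vr$. Suppose that the corresponding Hamiltonians have null vectors $\Psi_t\neq0$ for a sequence $t\to0$. Normalize the associated null vectors of $T_\ze$ in $\X_\ze^+$. By the Fredholm property a subsequence converges, to the vector associated with some $\Psi\in\ker H\setminus\{0\}$. In particular, $e^{-2b|x|}\mathcal F_y\Psi_t\to e^{-2b|x|}\mathcal F_y\Psi$ in $L^2(\Sigma_0)$. These functions have no poles, so inner products may be computed on $\Sigma_0$. We get
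\[
0=t^{-1}\ip\Psi{(V_t-V)(x)\Psi_t}\to\ip\Psi{Y(x)\Psi},
\]
which is a contradiction.
\end{proof}

From now on $V\in\Vr\cap C_0^\infty$. Choose $\rho_0$ so that $V=0$ and $\psi_0\neq0$ for $|x|\geq\rho_0$. For real even $a\in C_0^\infty(\{|x|>\rho_0\})$ put
\begin{equation}\label{family}
V_t=V+t\Delta_0a+t^2|\nabla a|^2,\qquad\Delta_0a=\psi_0^{-2}\Div(\psi_0^2\nabla a).
\end{equation}
For small $t$ this potential satisfies Assumption~\ref{ass}, with resonance function $e^{ta}\psi_0$. A dot denotes the derivative at $t=0$. We write $(u,u')=\int uu'\,dx$ and $\hat u(p)=\int\cos(p\cdot x)u(x)\,dx$, and we introduce the form factor
\[
\Phi(\omega)=\widehat{\psi_0\psi_1}(k_1\omega/\sqrt3).
\]

\begin{lem}\label{lem-form}
The condition $\int_{\mathbb S^2}\Phi\neq0$ holds on an open and dense subset of $\Vr$.
\end{lem}

\begin{proof}
Let $k=k_1/\sqrt3$ and $E(x)=\sin(k|x|)/(k|x|)$. The mean of $\Phi$ is $(\psi_1,\psi_0E)$, which is continuous in $V$. Suppose that it vanishes at $V$. By first order perturbation theory, its derivative along \eqref{family} is
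\[
(a\psi_1,\psi_0E)-(\psi_1\Delta_0a,g),
\]
where $g\in L^2$ is a solution of $(h+k_1^2)g=\psi_0E$ which does not depend on $a$. The variation of $k_1$ only adds a multiple of $\psi_1$ to $g$.

Suppose that this derivative vanishes for all $a$, or for all radial $a$ in the radial case. Then $G=g/\psi_0$ satisfies $\Delta(\psi_1G)=\psi_1E$ for $|x|>\rho_0$, that is,
\[
k_1^2G+2\nabla\log\psi_1\cdot\nabla G+\Delta G=E.
\]
From $g=r_0(k_1)(\psi_0E-Vg)$ and $\Delta E=-k^2E$ we get $G=\frac3{4k_1^2}E+\cO(|x|^{-2})$, with the same error for the derivatives. By Harnack's inequality $\nabla\log\psi_1$ is bounded. At the points where $\sin(k|x|)=1$, the left-hand side is therefore $\frac12E+\cO(|x|^{-2})$. For large $|x|$ this is a contradiction.
\end{proof}

Assume in addition that $\ker H=\{0\}$. We compute the variations of $\varsigma$ and of $\alpha=\int_{\mathbb S^2}\alpha_1$. By \eqref{kernel} we have $K_0=w\cE w^*$, where
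\[
(\cE S)(x,\zeta)=\frac{c_0}{4\pi}\int_{\Sigma_0}\frac{\cos(p\cdot x)\,\hat S(p',\zeta')}{Q(\zeta,\zeta')}\,d\zeta'
\]
and the hat refers to $x$. The operator $\cE$ does not depend on $V$, and its kernel is symmetric for the bilinear pairing. Put
\[
S=w^*\phi_*,\qquad\Psi=-r_0(\lambda)S-\cE S.
\]
The equation for $\phi_*$ says that $\phi_*=Uw\Psi$, and so $S=V\Psi$.

We need a second solution, which contains an incoming two-cluster wave. Let $S_{\rm in}$ be the product of $V\psi_1(x)$ and the measure $d\omega$ on the sphere $q=k_1\omega$. Let $\phi'$ solve $\MM(0)\phi'=-w\cE S_{\rm in}$ on $\Sigma_0$ with $c_+=0$, and put
\[
S'=w^*\phi',\qquad\Psi'=-r_0(\lambda)S'-\cE(S'+S_{\rm in}).
\]
Then $S'=V\Psi'$. By uniqueness, $S$ and $S'$ are even in $\zeta$. By \eqref{pointwise} we have, near $q=0$ and locally in $L^2(dx)$,
\begin{equation}\label{Psi-small}
\Psi=\xi\psi_0+\cO(1),\qquad\xi=\cO(|q|^{-2}),
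\end{equation}
and the same holds for $\Psi'$.

The waves contained in $\Psi$ and $\Psi'$ are labelled by an index $l$, as in the following table. The letters $C_\pm,C,C'$ denote nonzero constants.
\[
\begin{array}{c|c|c|c|c}
l&\psi_l&k_l&\mathsf e_l(\rho)&n_l(\omega)\\\hline
0^\pm&\psi_0&0&\rho^{\mp is_0}&C_\pm c_\pm(\phi_*)\\
j=1,\dots,N&\psi_j&k_j&e^{2ik_j\rho/\sqrt3}&C\alpha_j(\omega)\\
{\rm in}&\psi_1&-k_1&e^{-2ik_1\rho/\sqrt3}&0
\end{array}
\]

\begin{lem}\label{lem-far}
For real $q\neq0$ we have $(\cE S)(\cdot,q)=r_0(|q|)\sigma(\cdot,q)$, where $\sigma$ is bounded. Uniformly in $q$ and $\omega$,
\begin{equation}\label{far}
\rho\,\sigma(\rho\omega,q)=\sum_\pm\sum_ln_l(\omega)\,\mathsf e_l(\rho)\,e^{\pm i\rho q\cdot\omega/\sqrt3}\,\widehat{V\psi_l}\Bigl(\frac{\pm2q+k_l\omega}{\sqrt3}\Bigr)+\cO(\rho^{-1/2}).
\end{equation}
The same holds for $\cE(S'+S_{\rm in})$, with smooth coefficients $n'_l$ such that $n'_{\rm in}=C'$.
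\end{lem}

\begin{proof}
Move the contour to the real axis, and regard $S$ and $\Psi$ as tempered distributions. We first show that $S$, as an $L^2$-valued function of $q$, decreases rapidly at infinity together with its derivatives. In position space $-H_0\Psi$ is the sum of the three rotations of $S=V\Psi$, so $H\Psi=0$. By elliptic regularity $\Psi\in H^{k,-n}(\R^6)$ for some $n$ and all $k$. Hence $\jap q^kS\in H^{-n}(\R^3_q;L^2)$ for all $k$. All $q$-derivatives of $S$ are bounded for large $q$, by \eqref{extension} and Cauchy's estimates. Interpolation on unit balls proves the claim. The argument applies also to $S'+S_{\rm in}$, because $-r_0(k_1)V\psi_1=\psi_1$.

Since $p^2+q^2=\frac43Q$, we have
\[
\sigma(x,q)=\frac{c_0}{6\pi}\sum_\pm e^{\pm iq\cdot x/\sqrt3}\int e^{\pm2iq'\cdot x/\sqrt3}\,\hat S\Bigl(\frac{2q+q'}{\sqrt3},q'\Bigr)dq'.
\]
Up to rapidly decreasing terms, only the singularities of $S$ contribute. By \eqref{pointwise}, the singularity at $q'=0$ is $\xi_cV\psi_0$ plus a symbol of order $-\frac32$. The Fourier transform of $|q'|^{-2\pm is_0}$ is a nonzero multiple of $|y|^{-1\mp is_0}$, and that of the remainder is $\cO(|y|^{-3/2})$. At $|q'|=k_j$ we use \eqref{amplitude} and the far field formula
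\[
\int\frac{e^{iq'\cdot y}u(q')}{q'^2-k^2-i0}\,dq'=2\pi^2\,u\Bigl(\frac{ky}{|y|}\Bigr)\frac{e^{ik|y|}}{|y|}+\cO(|y|^{-2}),\qquad u\in C_0^\infty.
\]
By stationary phase, $S_{\rm in}$ contributes one outgoing and one incoming wave. The estimates are uniform in $q$, because $S$ has compact support in $x$.
\end{proof}

\begin{lem}\label{lem-var}
Let
\[
L(a)=\int_{\Sigma_0}(\Psi,(\Delta_0a)\Psi)\,d\zeta,\qquad L'(a)=\int_{\Sigma_0}(\Psi',(\Delta_0a)\Psi)\,d\zeta.
\]
Along \eqref{family} we have
\[
i\beta_0\gamma\,\dot\varsigma=L(a),\qquad\dot\alpha=-L'(a)+\cO(\|\psi_1\Delta_0a\|_{L^1\cap L^2}).
\]
\end{lem}

\begin{proof}
A subscript $t$ marks the objects belonging to $V_t$. Let
\[
\ell_t(u)=\int_{\mathbb S^2}(V_t\psi_{1,t},u(\cdot,k_{1,t}\omega))\,d\omega,
\]
so that $\alpha(V_t)=\ell_t(\cE S_t)$. We have $(\Psi,(V_t-V)\Psi_t)=(\Psi,S_t)-(S,\Psi_t)$, and the terms containing $r_0$ cancel. Integrate over $\Sigma_0\cap\{|q|>r\}$ and let $r\to0$, using the symmetry of $\cE$ and \eqref{green}. Do the same with $\Psi'$. This gives
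\begin{align*}
\int_{\Sigma_0}(\Psi,(V_t-V)\Psi_t)\,d\zeta&=i\beta_0\gamma(\varsigma_t-\varsigma),\\
\int_{\Sigma_0}(\Psi',(V_t-V)\Psi_t)\,d\zeta&=-i\beta_0c_-(\phi')-\ell_0(\cE S_t)=-\ell_0(\cE S_t-\cE S),
\end{align*}
where the last equality uses the case $t=0$.

Green's formula in $\R^3$ gives $(\psi_0,(V_t-V)e^{ta}\psi_0)=0$. By \eqref{Psi-small}, which holds uniformly in $t$, the integrands are thus $\cO(|t||q|^{-2})$ near the origin. Away from the origin $\phi_{*,t}\to\phi_*$ in $L^2$. So we may divide by $t$ and pass to the limit. We obtain the first formula, and $\dot\alpha=-L'(a)+\dot\ell(\cE S)$. Finally, $|\dot k_1|+\|\dot\psi_1\|\lesssim\|\psi_1\Delta_0a\|$, and $\cE S$ is bounded in $x$ for $|q|=k_1$, by Lemma~\ref{lem-far}.
\end{proof}

We now move the perturbation to infinity. Fix $\omega\in\mathbb S^2$ and a real even $a_0\in C_0^\infty$, and let
\[
a_\rho(x)=\rho^2\bigl(a_0(x-\rho\omega)+a_0(x+\rho\omega)\bigr).
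\]

\begin{lem}\label{lem-L}
Put $k_{ll'}=(k_l+k_{l'})/\sqrt3$. There is a constant $C\neq0$ such that, as $\rho\to\infty$,
\[
L'(a_\rho)=C\sum_{k_{ll'}\neq0}n_l(\omega)\,n'_{l'}(\omega)\,k_{ll'}^2\,\hat a_0(2k_{ll'}\omega)\,\widehat{\psi_l\psi_{l'}}(k_{ll'}\omega)\,\mathsf e_l(\rho)\,\mathsf e_{l'}(\rho)+o(1).
\]
The same formula holds for $L(a_\rho)$, with $n_{l'}$ in place of $n'_{l'}$.
\end{lem}

\begin{proof}
We treat $L'$; the proof for $L$ is identical. On the part $|q|\geq r_1$ of $\Sigma_0$ we have, for large $|x|$,
\[
r_0(\lambda)S=\cO(e^{-r_1|x|/2}\|S(\cdot,\zeta)\|),\qquad\cE S=\cO(e^{r_1|x|/10}),
\]
and likewise for $\Psi'$. So in this part the terms containing $r_0S$ or $r_0S'$ are exponentially small in $\rho$. The remaining term is holomorphic in $\lambda$, and we move it to the real axis. There its $x$-integral is $\cO(|q|^{-4})$, uniformly in $\rho$, because $|\sigma|\lesssim|x|^{-1}$.

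For $|q|<r_1$ the contour is real. Since $-r_0V\psi_0=\psi_0-q^2r_0\psi_0$, equation \eqref{Psi-small} gives
\[
\Psi=\xi\psi_0-r_0(|q|)\bigl(\sigma+q^2\xi\psi_0+S_1\bigr),
\]
where $S_1$ is bounded in $L^2$ and is supported in $\operatorname{supp}V$. If $|u|\leq|x|^{-1}$, then Newton's theorem gives
\[
|r_0(|q|)u|\lesssim\min(|q|^{-2}|x|^{-1},|q|^{-1}),\qquad|\nabla r_0(|q|)u|\lesssim|q|^{-1}|x|^{-1}.
\]
The same bounds hold for $u=S_1$ and large $|x|$. For large $|x|$ the quotient $G=\Psi/\psi_0$ therefore satisfies
\[
|G|\lesssim|q|^{-2},\qquad|\nabla G|\lesssim|q|^{-1},\qquad\Delta_0G=q^2G+\sigma/\psi_0=\cO(1),
\]
and so does $G'=\Psi'/\psi_0$. Hence
\[
(\Psi',(\Delta_0a_\rho)\Psi)=\int a_\rho\,\psi_0^2\,\Delta_0(GG')\,dx=\cO(|q|^{-2}),
\]
uniformly in $\rho$. We have found an integrable majorant, and may compute the asymptotics at fixed $q\neq0$.

Put $x=\rho\omega+x'$, $\pi_l^\pm=(\pm q+2k_l\omega)/\sqrt3$ and $p_l^\pm=(\pm2q+k_l\omega)/\sqrt3$. We have $(\pi_l^\pm)^2+q^2=(p_l^\pm)^2+k_l^2$ and $\widehat{V\psi_l}(p)=-(p^2+k_l^2)\hat\psi_l(p)$. So \eqref{far} gives, locally uniformly in $x'$,
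\[
-\rho\,(\cE S)(x,q)=\sum_\pm e^{\pm i\rho q\cdot\omega/\sqrt3}\sum_ln_l(\omega)\,\mathsf e_l(\rho)\,e^{i\pi_l^\pm\cdot x'}\,\hat\psi_l(p_l^\pm)+o(1).
\]
The term $r_0S$ is exponentially small, and $\rho^{-2}\Delta_0a_\rho\to\Delta a_0(x')$. The bump at $-\rho\omega$ gives an equal contribution, by evenness.

Multiply the expansions for $\Psi$ and $\Psi'$, and integrate against $\Delta a_0$. All resulting terms are integrable in $q$. For $k_l=k_{l'}=0$ this holds because $\widehat{\Delta a_0}$ vanishes to second order at zero. Terms with equal signs contain the factor $e^{\pm2i\rho q\cdot\omega/\sqrt3}$, so their integrals tend to zero. For opposite signs we have $\pi_l^++\pi_{l'}^-=2k_{ll'}\omega$ and $p_l^++p_{l'}^-=k_{ll'}\omega$. The $x'$-integral is $-4k_{ll'}^2\hat a_0(2k_{ll'}\omega)$, and the $q$-integral is a constant times $\widehat{\psi_l\psi_{l'}}(k_{ll'}\omega)$.
\end{proof}

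\begin{proof}[Proof of Theorem~\ref{thm-gen}]
A finite sum of distinct functions $\rho^{i\tau}e^{i\nu\rho}$, with $\tau,\nu$ real, tends to zero only if all its coefficients vanish. Indeed, these functions are orthonormal for the mean with respect to $d\rho/\rho$. Choose $a_0$ radial with $\hat a_0\neq0$ on the sphere of radius $2k_1/\sqrt3$.

Let $\mathcal U\subset\Vr$ be open and nonempty. By Lemmas~\ref{lem-kerH} and~\ref{lem-form}, we may shrink $\mathcal U$ so that $\ker H=\{0\}$ and $\Phi\not\equiv0$ throughout $\mathcal U$. Take $V\in\mathcal U\cap C_0^\infty$, and take $\omega$ with $\Phi(\omega)\neq0$. In $L'(a_\rho)$, the function $\rho^{-is_0}e^{-2ik_1\rho/\sqrt3}$ arises only from $(l,l')=(0^+,{\rm in})$. Its coefficient is a nonzero multiple of $\Phi(\omega)$, because $c_+(\phi_*)=1$. So $L'(a_\rho)$ does not tend to zero. Since $\psi_1$ decays exponentially, Lemma~\ref{lem-var} gives $\dot\alpha\neq0$ for some $\rho$. We can therefore shrink $\mathcal U$ so that $\alpha\neq0$ throughout $\mathcal U$. Then $|\varsigma|<1$ on $\mathcal U$, by \eqref{main-flux}.

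Take again $V\in\mathcal U\cap C_0^\infty$. The functions $\alpha_1$ and $\Phi$ are real analytic and not identically zero, so $\alpha_1(\omega)\Phi(\omega)\neq0$ for some $\omega$. In $L(a_\rho)$, the function $\rho^{-is_0}e^{2ik_1\rho/\sqrt3}$ arises only from the two equal terms $(0^+,1)$ and $(1,0^+)$, because the ground state is simple. Its coefficient is a nonzero multiple of $\alpha_1(\omega)\Phi(\omega)$. Thus $\dot\varsigma\neq0$ for some $\rho$, and $\mathcal U$ contains a potential with $\varsigma\neq0$.

In the radial case, compute the variations within the class of even potentials. At a radial $V$ they are rotation invariant linear functionals of $a$. So $a_\rho$ may be replaced by its spherical average, and then $V_t$ is radial.

This proves density. The last assertion follows from Theorem~\ref{thm-res} and Corollary~\ref{cor-ac}.
\end{proof}

\appendix
\section{Computation of the symbols $\tau_\ell$}\label{app}

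We prove Lemma~\ref{lem-symbol}. The formulas for $\tau_\ell$ are classical, cf.~\cite{Da,MF,So}. We use the Funk--Hecke formula with $\omega\cdot\omega'=2\cos t'$, the integral
\[
\int_0^\infty\frac{r^{is}\,dr}{1+2r\cos t'+r^2}=\frac{\pi\sinh(st')}{\sin t'\,\sinh(\pi s)},
\]
and the substitution $t'=\frac\pi2\pm t$. With the Legendre polynomials $P_\ell$ this gives
\[
\tau_\ell(s)=\frac8{\sqrt3}\int_0^{\pi/6}P_\ell(2\sin t)\,\varrho_\ell(s,t)\,dt,\qquad
\varrho_\ell(s,t)=\begin{cases}\cosh(st)/\cosh(\pi s/2),&\ell\text{ even},\\-\sinh(st)/\sinh(\pi s/2),&\ell\text{ odd}.\end{cases}
\]

Recall that $|\sinh(u+iu')|^2=\sinh^2u+\sin^2u'$. For $0\leq t\leq\frac\pi6$, convexity gives $|\sinh(ut)|\leq\frac{2t}\pi|\sinh(\pi u/2)|$. Also $\sin(\pi u'/2)\geq\frac34u'$ on $[0,\frac65]$. Hence
\[
|\varrho_1(s,t)|\leq\tfrac43t<1\quad\text{for $|\im s|\leq\tfrac65$}.
\]
For even $\ell\geq2$ we have $\int_0^{\pi/6}P_\ell(2\sin t)\cos t\,dt=0$. So $\varrho_\ell$ may be replaced by
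\[
\frac{\cosh(st)-\cos t}{\cosh(\pi s/2)}=\varrho_1\Bigl(\frac{s+i}2,t\Bigr)\,\varrho_1\Bigl(\frac{s-i}2,t\Bigr),
\]
which is holomorphic in the strip and obeys the same bound. Thus for all $\ell\geq1$
\[
|\tau_\ell(s)|\leq\frac8{\sqrt3}\int_0^{\pi/6}\frac{4t}3\,dt=\frac{4\pi^2}{27\sqrt3}<0.85.
\]

For $\ell=0$ we have $\tau_0(s)=8\sinh(\pi s/6)/(\sqrt3\,s\cosh(\pi s/2))$, which has poles at $\pm i$ and tends to zero at infinity in the strip. Partial fractions give
\[
s\coth\Bigl(\frac{\pi s}2\Bigr)\bigl(1-\tau_0(s)\bigr)=\frac2\pi-\frac8{3\sqrt3}+\frac4\pi\sum_{n\geq1}\Bigl(1-\frac{4(-1)^n\sin(n\pi/3)}{\sqrt3\,n}\Bigr)\frac{s^2}{s^2+4n^2}.
\]
The coefficients in the sum are nonnegative, and the first one is positive. So the right-hand side can be real only if $s^2$ is real. As a function of $s^2>-4$ it has a positive derivative. It is negative at zero and tends to $+\infty$. Its only zeros in the strip are therefore the simple zeros $\pm s_0$ given by \eqref{s0}, and $\tau_0'(s_0)<0$.

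\end{document}
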